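\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{logprob}{Logspace problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\newword}[1]{\textbf{#1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Rec}{\mathrm{Rec}}
\newcommand{\tG}{\widetilde{\Gamma}}

\begin{document}

\title[Hyperbolic groups in almost logarithmic space]{Hyperbolic groups have word problem in almost logarithmic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

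\begin{abstract}
The word problem of a finitely generated linear group can be solved in logarithmic space. Hyperbolic groups need not be linear, and for them the best space bound has been $O(\log^2 n)$ since 1992. We show that every hyperbolic group has word problem solvable in deterministic space $O(\log n\log\log n)$. For infinite groups this is optimal up to the factor $\log\log n$, which we are not able to remove. The same bound holds for the conjugacy problem and for computing shortlex normal forms. We also show that the word problem lies in LOGDCFL. Our main tool is a system of addresses, reminiscent of the contracting action used by Belk, Bleak, Matucci, and Zaremsky, in which the analog of the nucleus is trivial for all of the products that a given word calls for.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

In 1977, Lipton and Zalcstein \cite{LZ} showed that the word problem of a free group can be solved using a logarithmic amount of memory. The corresponding question for the groups that most resemble free groups is a long-standing one.

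\begin{logprob}
Does every hyperbolic group have word problem solvable in deterministic space $O(\log n)$?
\end{logprob}

Here the group $G$ and a finite generating set are fixed. A word of length $n$ is given on a read-only tape, and one must decide whether it represents the identity. The \newword{space} used by an algorithm is the amount of work tape that it needs.

The time complexity of this problem is completely understood. Dehn's algorithm runs in linear time, and Holt \cite{Holt} showed that even real time suffices. These algorithms use linear space. The method of Lipton and Zalcstein is to multiply matrices modulo small primes, and together with work of Simon \cite{Simon} it covers all finitely generated linear groups. However, there are non-linear hyperbolic groups \cite{Kapovich,CST}, and a recent preprint \cite{OAI} constructs one that is not even residually finite, so that no method based on finite quotients can cover them all.

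For arbitrary hyperbolic groups, Cai \cite{Cai} proved in 1992 that the word problem lies in $\mathrm{NC}^2$, and Lohrey \cite{Lohrey} improved this to LOGCFL. Both results give space $O(\log^2 n)$. To our knowledge no smaller space bound has been found since, and no algorithm has been given that uses polynomial time and polylogarithmic space at once. See \cite{EEO,BFLW} for more on computing in groups with little space.

\subsection{Statement of results and background}

Our main result reduces the exponent of $\log n$ from $2$ to its optimal value.

\begin{maintheorem}[Almost logarithmic space]\label{thm:A}
Every hyperbolic group has word problem solvable in deterministic space $O(\log n\log\log n)$.
\end{maintheorem}

An infinite hyperbolic group has an element $g$ of infinite order. By the usual pumping argument, a deterministic machine using space $o(\log n)$ cannot tell $g^mg^{-m}$ from $g^{m+m!}g^{-m}$ when $m$ is large. Theorem~\ref{thm:A} therefore determines the space complexity of the word problem of every infinite hyperbolic group to be $(\log n)^{1+o(1)}$. We stress that it falls short of the logspace problem as stated above, by the factor $\log\log n$.

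The algorithm computes more than a yes or no answer, and this leads to the following.

\begin{maintheorem}\label{thm:B}
In every hyperbolic group, shortlex normal forms can be computed and the conjugacy problem can be solved in deterministic space $O(\log n\log\log n)$.
\end{maintheorem}

Our third result makes Lohrey's bound deterministic. Recall that \newword{LOGCFL} and \newword{LOGDCFL} are the classes of languages that reduce in logarithmic space to a context-free language and to a deterministic context-free language, respectively. By a theorem of S.~Cook \cite{Cook}, every language in LOGDCFL can be decided in polynomial time and space $O(\log^2n)$ simultaneously.

\begin{maintheorem}\label{thm:C}
The word problem of every hyperbolic group lies in \textup{LOGDCFL}.
\end{maintheorem}

In particular, the earlier bounds are unlikely to be sharp. If the word problem of some hyperbolic group were complete for LOGCFL, or merely hard for NL, then NL would be contained in both LOGDCFL and $\mathrm{DSPACE}(\log n\log\log n)$.

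\subsection{Outline of the proof}

We use addresses that resemble those in the proof by Belk, Bleak, Matucci, and Zaremsky \cite{BBMZ} that hyperbolic groups embed in finitely presented simple groups. Building on \cite{BBM}, they give the points of the horofunction boundary addresses, which are paths in a finite type graph. Their contracting lemma shows that every group element acts on these addresses by replacing a prefix, as in a Thompson group, and then applying to the tail one of finitely many maps that form the \emph{nucleus}. Thus multiplication in a hyperbolic group is cutting and pasting of strings, up to a finite amount of correction. For self-similar groups, contraction is known to give logarithmic space \cite{BFLW}. That argument does not apply here, since a hyperbolic group element reaches the nucleus only at a depth comparable to its length.

A non-trivial element of the nucleus may rewrite an entire tail, which is expensive. With our addresses this does not happen. We also have a finite type graph, but use the Green metric in place of the word metric, and round it off at a threshold $\theta$. For most $\theta$, the analog of the nucleus is then trivial for all of the products arising from a given word of length $n$. More precisely, the address of such a product consists of a prefix of one address, a new piece of length $O(\log n)$, and a suffix of another address. This is Proposition~\ref{prop:splice}, and Theorem~\ref{thm:C} follows from it quickly.

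The geometric construction owes much to the canonical representatives of Rips and Sela \cite{RS}, from which we take cylinders, slices, and the choice of a generic parameter. Our treatment of torsion is adapted from Dahmani and Guirardel \cite{DG}. For $n$ triangles, the method of \cite{RS} allows an error region of size linear in $n$. We obtain $O(\log n)$ by using the strong hyperbolicity of the Green metric, which is due to Nica and \v{S}pakula \cite{NS}.

To prove Theorem~\ref{thm:A} we multiply the letters of the input along a balanced binary tree. The addresses are too long to store, so they must be queried recursively. Storing one position at each of the $\log n$ levels would again cost $\log^2 n$. We avoid this with the method by which J.~Cook and Mertz \cite{CM} solved the tree evaluation problem, in which all levels share a few registers and their previous contents are cancelled by interpolation. Their theorem does not apply directly, since it requires each node to have a short value. We instead regard a query to an address as a polynomial function of the position being queried. Cutting and pasting only shifts positions, so the degrees of these polynomials add from level to level and do not multiply. This is what makes interpolation affordable.

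\subsection{Open questions}

The first question is what remains of the logspace problem.

\begin{question}
Can the factor $\log\log n$ be removed from Theorem~\ref{thm:A}?
\end{question}

The factor arises only in Proposition~\ref{prop:evaluate}, for the same reason as in \cite{CM}. It also means that our bound on the running time is $n^{O(\log\log n)}$.

\begin{question}
Can the word problem of a hyperbolic group be solved in polynomial time and space $o(\log^2n)$ simultaneously?
\end{question}

\begin{question}
Does Theorem~\ref{thm:A} hold for the full, contracting rational similarity groups of \cite{BBMZ}, or even for Thompson's group $V$?
\end{question}

\medskip

We construct the addresses in Section~\ref{sec:addresses} and describe how they multiply in Section~\ref{sec:multiply}. Section~\ref{sec:poly} develops the evaluation procedure, and Section~\ref{sec:compute} uses it to compute addresses. The three theorems are proved in Section~\ref{sec:end}.

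\section{Addresses in a hyperbolic group}\label{sec:addresses}

In this section we assign to each pair of group elements a path in a fixed finite graph. Until Section~\ref{sec:end}, $G$ is a non-elementary hyperbolic group with a finite symmetric generating set $A$. All implied constants depend only on $G$ and $A$, and $\log n$ means $\log_2n$.

\subsection{The Green metric}

Let $(X_j)$ be the simple random walk on $G$ starting at the identity, and let $\mathcal{G}(g)=\sum_{j\ge0}\mathrm{Prob}(X_j=g)$. The \newword{Green metric} is
\[
d(x,y)=\ln\mathcal{G}(1)-\ln\mathcal{G}(x^{-1}y).
\]
Balls, diameters, and Gromov products
\[
(x|y)_p=\tfrac12\bigl(d(x,p)+d(y,p)-d(x,y)\bigr)
\]
refer to this metric unless we say otherwise. We need three known facts about it.

\begin{theorem}\label{thm:green}
The Green metric has the following properties.
\begin{enumerate}
\item \textup{(See \cite{BHM}.)} It is a left-invariant metric, bi-Lipschitz equivalent to the word metric.
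\item \textup{(Ancona \cite{Ancona}; see also \cite{BHM}.)} There is a positive integer $\tau$ such that $(x|y)_p\le\tau$ whenever $p$ lies on a word geodesic from $x$ to $y$.
\item \textup{(Nica--\v{S}pakula \cite{NS}.)} There is an $\varepsilon>0$ such that, for all $x,y,z,p\in G$,
\[
e^{-\varepsilon(x|y)_p}\le e^{-\varepsilon(x|z)_p}+e^{-\varepsilon(z|y)_p}.
\]
\end{enumerate}
\end{theorem}

By (3), we have $(x|y)_p\ge\min\{(x|z)_p,(z|y)_p\}-\delta$ with $\delta=(\ln2)/\varepsilon$. We will also use the inequality $(x|y)_p\ge(x|y)_q-d(p,q)$, which holds in any metric space.

\begin{lemma}\label{lem:approx}
Given $\ell$ and a word of length at most $\ell$ representing $g$, one can compute $d(1,g)$ to within $2^{-\ell}$ in space $O(\ell)$.
\end{lemma}

\begin{proof}
Since $G$ is non-amenable, Kesten's theorem gives $\varrho<1$ with $\mathrm{Prob}(X_j=g)\le\varrho^j$ for all $j$ and $g$. Also $\mathcal{G}(g)\ge|A|^{-\ell}$. Hence the first $O(\ell)$ terms of the series give $\mathcal{G}(g)$ and $\mathcal{G}(1)$ with relative error at most $2^{-\ell-3}$. Each term is found by listing the words of length $j$ and applying Dehn's algorithm. The resulting numbers have $O(\ell)$ bits, and their logarithms can be approximated in space $O(\ell)$ using power series.
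\end{proof}

\subsection{Cylinders and tracks}

For $x,y\in G$, define the \newword{height} of a point $p$ by
\[
t_{xy}(p)=(p|y)_x=d(x,p)-(x|y)_p.
\]
We write $t$ for $t_{xy}$ when the pair is understood. This function is $1$-Lipschitz, it attains its minimum $0$ at $x$ and its maximum $d(x,y)$ at $y$, and $t_{yx}=d(x,y)-t_{xy}$.

Let $C^+(x,y)=\{p\mid(x|y)_p\le\tau+3\}$. If $p,q\in C^+(x,y)$, then the inequality $(p|q)_x\ge\min\{t(p),t(q)\}-\delta$ gives
\begin{equation}\label{eq:thin}
d(p,q)\le|t(p)-t(q)|+2(\tau+3+\delta).
\end{equation}
In particular, only boundedly many points of $C^+(x,y)$ have height in a given interval of length one. Now fix a \newword{threshold} $\theta\in[\tau+1,\tau+2]$.

\begin{definition}[Cylinder, slice, track]
The \newword{cylinder} of $(x,y)$ is the finite set $C(x,y)=\{p\mid(x|y)_p<\theta\}$. The \newword{rank} of a point $p\in C(x,y)$ is
\[
\rho(p)=\#\{q\in C(x,y)\mid t(p)-t(q)>\theta\}-\#\{q\in C(x,y)\mid t(q)-t(p)>\theta\}.
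\]
The \newword{slices} $\sigma_1,\dots,\sigma_{m-1}$ are the nonempty level sets of $\rho$, in order of increasing rank. The \newword{track} from $x$ to $y$ is the sequence $\sigma_0,\sigma_1,\dots,\sigma_m$, where $\sigma_0=\{x\}$ and $\sigma_m=\{y\}$.
\end{definition}

Tracks are $G$-equivariant, and the track from $y$ to $x$ is the reverse of the track from $x$ to $y$. The rank is a non-decreasing function of the height. Hence $x\in\sigma_1$ and $y\in\sigma_{m-1}$, and $t(p)\le t(q)$ whenever $p\in\sigma_i$ and $q\in\sigma_j$ with $i<j$. Moreover, $t(q)-t(p)>\theta$ implies $\rho(q)>\rho(p)$, so heights vary by at most $\theta$ on each slice.

\begin{lemma}\label{lem:shape}
There is a constant $\kappa\ge1$, independent of $x$, $y$, and $\theta$, such that for $0\le i\le j\le m$, $p\in\sigma_i$, and $q\in\sigma_j$, we have
\[
\frac{j-i}{\kappa}-\kappa\le t(q)-t(p)\le d(p,q)\le\kappa(j-i+1).
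\]
\end{lemma}

\begin{proof}
If $i=j$ then $t(q)-t(p)\ge-\theta$. If $i<j$, then the $j-i-1$ intermediate slices are disjoint and have heights in $[t(p),t(q)]$, so the first inequality follows from the observation after \eqref{eq:thin}. The second holds since $t$ is $1$-Lipschitz. For the third, $C(x,y)$ contains a word geodesic from $x$ to $y$ by Theorem~\ref{thm:green}(2), so the gaps between consecutive heights in $C(x,y)$ are bounded. Thus $|t(q)-t(p)|=O(j-i+1)$, and \eqref{eq:thin} applies.
\end{proof}

\subsection{The type graph}

A slice may have a non-trivial finite stabilizer. To write tracks as words we need to break this symmetry, much as a rigid structure is chosen on the tree of atoms in \cite{BBM,BBMZ}.

Let $\mathcal{S}$ be the set of nonempty subsets of $G$ of diameter at most $2\kappa$, and let $M$ be a common multiple of their cardinalities. For $\sigma\in\mathcal{S}$, let
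\[
\Fr(\sigma)=\sigma\times\{1,\dots,M/|\sigma|\},
\]
with $G$ acting on the first coordinate. For each inclusion $\sigma\subseteq\omega$ in $\mathcal{S}$, choose a bijection $\beta_{\sigma,\omega}\colon\Fr(\sigma)\to\Fr(\omega)$ in such a way that $\beta_{g\sigma,g\omega}\circ g=g\circ\beta_{\sigma,\omega}$ for all $g\in G$. This is possible because the stabilizer of the pair $(\sigma,\omega)$ acts freely on both $\Fr(\sigma)$ and $\Fr(\omega)$, and both sets have $M$ elements. So we can choose an equivariant bijection for one pair in each orbit and translate it.

\begin{definition}[Type graph]
A \newword{marking} of $\sigma\in\mathcal{S}$ is a bijection $f\colon\{1,\dots,M\}\to\Fr(\sigma)$. Let $\tG$ be the directed graph whose vertices are the marked sets $(\sigma,f)$, with an edge
\[
(\sigma,f)\longrightarrow\bigl(\sigma',\ \beta_{\sigma',\omega}^{-1}\circ\beta_{\sigma,\omega}\circ f\bigr)
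\]
whenever $\sigma'\in\mathcal{S}$ and $\omega=\sigma\cup\sigma'\in\mathcal{S}$. The group $G$ acts freely on $\tG$, and the \newword{type graph} is the finite graph $\Gamma=G\backslash\tG$.
\end{definition}

We view paths in $\Gamma$ as words whose letters are edges, numbered from $0$, and we write $u[i,j)$ for the subword of $u$ in positions $i,\dots,j-1$. Since the action is free, a path in $\Gamma$ has a unique lift to $\tG$ through any given lift of one of its vertices. Every edge has a reverse, so every path $u$ has a reverse $\overline{u}$. Finally, the symmetric group $\Sym(M)$ acts on markings by precomposition, and this induces automorphisms of $\Gamma$ that we call \newword{relabelings}.

Let $f_x$ be the marking $i\mapsto(x,i)$ of $\{x\}$. By Lemma~\ref{lem:shape}, the union of two consecutive sets in a track lies in $\mathcal{S}$, so a marking of the first set turns the track into a path in $\tG$.

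\begin{definition}[Address]
For $x,y\in G$ and $\pi\in\Sym(M)$, the \newword{address} $\alpha(x,y,\pi)$ is the image in $\Gamma$ of the track from $x$ to $y$ with initial marking $f_x\circ\pi$. If the final marking is $f_y\circ\pi'$, we call $\pi'$ the \newword{final permutation}.
\end{definition}

The following properties are immediate from the definitions and Lemma~\ref{lem:shape}.
\begin{enumerate}
\item The address $\alpha(x,y,\pi)$ has length $O(d(x,y)+1)$, and it is obtained from $\alpha(x,y,1)$ by relabeling each letter.
\item Its last letter determines $\pi'$, and its reverse is $\alpha(y,x,\pi')$.
\item The addresses $\alpha(y,x,\pi)$ and $\alpha(y,z,\pi)$ agree for exactly as long as the tracks from $y$ to $x$ and from $y$ to $z$ agree.
\item We have $x=y$ if and only if $\alpha(x,y,\pi)$ has length two and its lift begins and ends at the same subset of $G$.
\end{enumerate}

\section{Multiplying addresses}\label{sec:multiply}

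In this section we show that, for most thresholds, addresses are multiplied by cutting and pasting. Fix a word $w=s_1\cdots s_n$ over $A\cup\{1\}$ with $n$ large, and let $g_i=s_1\cdots s_i\in G$ for $0\le i\le n$.

\subsection{The local rule}

Let $D=2\kappa+\tau+2+2(\tau+3+\delta)$. The \newword{tests at $p$} for a pair $(x,y)$ are the inequalities
\[
(x|y)_q<\theta\qquad\text{and}\qquad t_{xy}(q')-t_{xy}(q)>\theta,
\]
where $q$ and $q'$ range over the ball $B(p,D)$, and the second is tested only when $q,q'\in C(x,y)$. Their outcomes form a bounded amount of data, and they play the role that atoms play in \cite{BBMZ}.

\begin{lemma}[The local rule]\label{lem:rule}
Let $\sigma_0,\dots,\sigma_m$ be the track from $x$ to $y$, let $l<m$, and let $p\in\sigma_l$. There is a fixed equivariant rule which, given the outcomes of the tests at $p$ and given whether $l=0$, determines whether $l=m-1$, and determines $\sigma_{l+1}$ if $l<m-1$.
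\end{lemma}

\begin{proof}
Let $U=C(x,y)\cap B(p,2\kappa)$ and let $q\in U$. A point of $C(x,y)$ contributes equally to $\rho(p)$ and $\rho(q)$ unless its height is within $2\kappa+\theta$ of $t(p)$. In the latter case it lies in $B(p,D)$, by \eqref{eq:thin}. Thus the tests determine $U$ and the function $\rho-\rho(p)$ on $U$.

By Lemma~\ref{lem:shape} we have $\sigma_{l+1}\subseteq U$. If $l=0$, then $\sigma_1$ is the set on which this function vanishes. If $l>0$, then $l=m-1$ exactly when the function takes no positive value, and otherwise $\sigma_{l+1}$ is the set on which it takes its least positive value.
\end{proof}

\subsection{The contracting lemma}

Let $\Theta=\{\tau+1+jn^{-5}\mid0\le j<n^5\}$, and let $\eta=n^{-5}/3$. We call $\theta\in\Theta$ \newword{safe} if, for all $x,y\in\{g_0,\dots,g_n\}$ and all $q,q'\in C^+(x,y)$, both $(x|y)_q$ and $t_{xy}(q')-t_{xy}(q)$ differ from $\theta$ by more than $\eta$.

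\begin{lemma}\label{lem:safe}
The proportion of $\theta\in\Theta$ that are not safe is $O(1/n)$.
\end{lemma}

\begin{proof}
There are $O(n^2)$ pairs $(x,y)$, and each $C^+(x,y)$ has $O(n)$ points. So there are $O(n^4)$ numbers to avoid, and each rules out at most one element of $\Theta$.
\end{proof}

The next lemma is our counterpart of the contracting lemma of \cite{BBMZ}. There, the effect of a distant change is confined to a finite nucleus. Here it disappears altogether at distance $O(\log n)$. Given a number $R$, we say that $(x',y')$ is a \newword{proxy for $(x,y)$ at $p$} if
\[
\bigl(x'=x\ \text{ or }\ (x|x')_p\ge R\bigr)\qquad\text{and}\qquad\bigl(y'=y\ \text{ or }\ (y|y')_p\ge R\bigr).
\]

\begin{lemma}[The contracting lemma]\label{lem:contract}
We can choose $R=O(\log n)$ so that the following holds. Let $\theta$ be safe, let $x,y\in\{g_0,\dots,g_n\}$, and let $(x',y')$ be a proxy for $(x,y)$ at $p$. Then the tests at $p$ have the same outcomes for $(x',y')$ as for $(x,y)$, even if the quantities tested are computed with error up to $\eta/2$.
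\end{lemma}

\begin{proof}
Let $q,q'\in B(p,D)$. If $x'\ne x$ then $(x|x')_q\ge R-D$, so for every $z\in G$, Theorem~\ref{thm:green}(3) gives
\[
\bigl|e^{-\varepsilon(x|z)_q}-e^{-\varepsilon(x'|z)_q}\bigr|\le e^{-\varepsilon(R-D)}.
\]
Hence replacing $x$ by $x'$ changes $\min\{(x|z)_q,2D\}$ by $O(e^{-\varepsilon R})$. The same holds for $y$ and $y'$. Now
\[
t_{xy}(q')-t_{xy}(q)=(y|q')_q-(x|q')_q,
\]
and each product on the right is at most $d(q,q')\le2D$. Therefore replacing $(x,y)$ by $(x',y')$ changes both this quantity and $\min\{(x|y)_q,2D\}$ by $O(e^{-\varepsilon R})$. For a suitable $R=O(\log n)$ the change is at most $\eta/2$. Since $\theta$ is safe and $2D>\tau+3$, no outcome is affected.
\end{proof}

We fix such an integer $R$, with $R>\kappa+\tau+2$. By Lemma~\ref{lem:approx}, the local rule at $p$ can be applied in space $O(\log n)$, provided that we know words of length $O(\log n)$ leading from $p$ to the two points of a proxy. In particular, taking $(x',y')=(x,y)$, we can compute the addresses $\alpha(g_i,g_{i\pm1},\pi)$ in space $O(\log n)$. These have bounded length.

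\subsection{Splicing}

Fix an integer $\Lambda=O(\log n)$ with $\Lambda/\kappa-\kappa\ge2R+2(\tau+2)$. The following is the main result of this section.

\begin{proposition}[Splicing addresses]\label{prop:splice}
Let $\theta$ be safe, let $x,y,z\in\{g_0,\dots,g_n\}$, and let $\pi_0\in\Sym(M)$. Let $\pi$ be the final permutation of $\alpha(x,y,\pi_0)$, let
\[
u=\alpha(y,x,\pi)\qquad\text{and}\qquad v=\alpha(y,z,\pi),
\]
and let $c$ be the length of their longest common prefix. Put $i=\min\{c+\Lambda,|u|\}$ and $j=\min\{c+\Lambda,|v|\}$. Then there are a word $J$ of length $O(\log n)$ and a permutation $\pi_1$ such that
\[
\alpha(x,z,\pi_0)=\alpha(x,y,\pi_0)\bigl[0,|u|-i\bigr)\cdot J\cdot\alpha(y,z,\pi_1)\bigl[j,|v|\bigr),
\]
and $\alpha(x,z,\pi_0)$ has the same final permutation as $\alpha(y,z,\pi_1)$.

Moreover, $J$ and $\pi_1$ can be computed in space $O(\log n)$ from $n$, $\theta$, $\pi$, $c$, $|u|$, $|v|$, and those letters of $u$ and $v$ whose positions lie in $[c-1,c+2\Lambda)$.
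\end{proposition}

\begin{proof}
Let $\sigma_0,\dots,\sigma_{|u|}$ and $\sigma'_0,\dots,\sigma'_{|v|}$ be the tracks from $y$ to $x$ and from $y$ to $z$, and let $\xi_0,\dots,\xi_m$ be the track from $x$ to $z$. Fix a point $p\in\sigma_c=\sigma'_c$.

\smallskip
\emph{Step 1: we have $d(y,p)>(x|z)_y-R$.} Suppose not. Both $d(y,x)$ and $d(y,z)$ are at least $(x|z)_y$, so $x$ and $z$ are at distance at least $R>\kappa$ from $p$. Then $\sigma_c$ contains neither of them, so $c<|u|-1$ and $c<|v|-1$. Also $(x|z)_p\ge(x|z)_y-d(y,p)\ge R$, so $(y,z)$ is a proxy for $(y,x)$ at $p$. Lemmas~\ref{lem:rule} and~\ref{lem:contract} now give $\sigma_{c+1}=\sigma'_{c+1}$, contrary to the definition of $c$.

\smallskip
\emph{Step 2: the two ends.} Let $a=|u|-i$ and $b=m-(|v|-j)$. We claim that
\begin{equation}\label{eq:ends}
(\xi_0,\dots,\xi_a)=(\sigma_{|u|},\dots,\sigma_i)\qquad\text{and}\qquad(\xi_b,\dots,\xi_m)=(\sigma'_j,\dots,\sigma'_{|v|}),
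\end{equation}
with $a<m$ and $b>0$. By symmetry it suffices to treat the statements about $a$. These are trivial if $a=0$, so suppose that $a>0$, in which case $i=c+\Lambda$. Let $q\in\sigma_l$ with $l\ge i$. By Lemma~\ref{lem:shape} and Step~1,
\[
t_{yx}(q)\ge t_{yx}(p)+2R+2\theta\ge(x|z)_y+R+\theta.
\]
Since $d(x,q)<t_{xy}(q)+\theta=d(x,y)-t_{yx}(q)+\theta$, we obtain
\begin{equation}\label{eq:nearx}
d(x,q)\le(y|z)_x-R.
\end{equation}
Hence $(y|z)_q\ge R$, so $(x,z)$ is a proxy for $(x,y)$ at $q$. Starting from $\{x\}$, the local rule therefore produces the same sets for both pairs until it reaches $\sigma_i$. As $i\ge1$, the rule produces $\sigma_i$ as a slice, so $a<m$. This proves the claim.

\smallskip
\emph{Step 3: the middle.} We next show that $0<b-a=O(\log n)$. Choose $q\in\xi_a$ and $q'\in\xi_b$. If $a=0$ or $b=m$, then $a<b$ by Step~2. Otherwise \eqref{eq:nearx} and its counterpart $d(z,q')\le(x|y)_z-R$ give
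\[
t_{xz}(q)\le(y|z)_x-R\qquad\text{and}\qquad t_{xz}(q')\ge d(x,z)-d(z,q')\ge(y|z)_x+R.
\]
Since $2R>\theta$, it again follows that $a<b$. Both $q$ and $q'$ lie within $\kappa(\Lambda+1)$ of $p$, so $b-a=O(\Lambda)$ by Lemma~\ref{lem:shape}.

Now give the track $\xi_0,\dots,\xi_m$ the initial marking $f_x\circ\pi_0$. By \eqref{eq:ends}, its first $a$ letters are those of $\alpha(x,y,\pi_0)$. Let $J$ consist of the next $b-a$ letters. The set $\xi_b=\sigma'_j$ has a marking $f$ coming from $v$, and it now receives a marking $f\circ\pi'$ for some permutation $\pi'$. From this point on, the marked track coincides with the marked track from $y$ to $z$ whose initial marking is $f_y\circ\pi\circ\pi'$. This proves the first assertion, with $\pi_1=\pi\circ\pi'$.

\smallskip
\emph{Step 4: computing the middle.} Lift the given letters of $u$ and $v$ to $\tG$, through a common lift of the vertex at position $c$. Up to a translation, which does not matter, this recovers the sets $\sigma_l$ and $\sigma'_l$ for $c\le l\le c+2\Lambda$ (as far as they exist), together with their markings. We record points by words of length $O(\log n)$ leading to them from $p$.

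Choose $x'\in\sigma_{\min\{c+2\Lambda,|u|\}}$. Either $x'=x$, or else $x'\in\xi_{a-\Lambda}$ by \eqref{eq:ends}. In the second case, let $q\in\xi_l$ with $l\ge a$, and write $t=t_{xz}$. We have $d(x,q)\ge t(q)$, $d(x',q)\ge t(q)-t(x')$, and $d(x,x')\le t(x')+\theta$, so Lemma~\ref{lem:shape} gives
\[
(x|x')_q\ge t(q)-t(x')-\theta/2\ge R.
\]
Choosing $z'\in\sigma'_{\min\{c+2\Lambda,|v|\}}$ in the same way, we see that $(x',z')$ is a proxy for $(x,z)$ at every point of $\xi_a,\dots,\xi_b$.

All of these points lie within $O(\log n)$ of $p$. We can therefore apply the local rule repeatedly in space $O(\log n)$, starting from $\xi_a=\sigma_i$. If $j<|v|$, we stop when the rule produces $\sigma'_j$, which is unambiguous because slices are disjoint. If $j=|v|$, we stop when the rule reports the last slice, and then append $\sigma'_j=\{z\}$. Carrying along the marking of $\sigma_i$ yields $J$ and $\pi_1$.
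\end{proof}

\section{Evaluating polynomial maps}\label{sec:poly}

This section involves no group theory. We describe a class of polynomial maps that can be evaluated in little space.

\subsection{Explicit maps}

Let $\E$ be the field of characteristic two with $\log n\le|\E|<2\log n$, and let $\F$ be its extension of degree $9$. Let $r=O(\log n/\log\log n)$, with the constant to be chosen later. A \newword{register} is a vector in $\F^r$, and occupies $O(\log n)$ bits. The finite fields that we use have $n^{O(1)}$ elements, so they can be constructed by exhaustive search in space $O(\log n)$.

We call a function $f\colon\E^r\to\E^r$ \newword{explicit} if it is computed in space $O(\log n)$ from its argument, the input word $w$, and $O(\log n)$ bits of parameters. Only finitely many different programs will be involved. We identify $f$ with the polynomial map $\F^r\to\F^r$ given by
\[
z\longmapsto\sum_{v\in\E^r}f(v)\prod_{k=1}^r\bigl(1-(z_k-v_k)^{|\E|-1}\bigr).
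\]
This is the unique polynomial extension of $f$ having degree less than $|\E|$ in each variable. It can be evaluated in space $O(\log n)$, and its total degree is at most
\[
\Delta=r(|\E|-1)=O(\log^2n).
\]
Suppose that the argument of $f$ is divided into two parts $(c,y)$, and that $f(c,y)$ is $\E$-affine in $y$ for each fixed $c$. Then by uniqueness the extension has the form $f_0(c)+\sum_kf_k(c)y_k$, where each $f_k$ has degree at most $\Delta$. In this case we say that $f$ is \newword{affine in $y$}.

\subsection{Expressions}

An \newword{expression} is a finite binary tree whose leaves are labeled by explicit maps and whose other nodes are labeled by $+$ or $\circ$. It defines a polynomial map $\F^r\to\F^r$ that preserves $\E^r$. We say that it is \newword{admissible} if, at every node $\Phi\circ\Psi$, the outer map $\Phi$ has degree at most $|\F|-2$.

A bounded number of maps whose outputs fit side by side in a register can be combined into a tuple at the cost of bounded extra depth. To do so, compose each with a linear map that moves its output to the right place, and add. We do this without further comment.

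The procedure in the next proof is that of Cook and Mertz \cite{CM}; see also \cite{Goldreich}. The use of registers with arbitrary initial contents goes back to Ben-Or and Cleve \cite{BC}. The only change is that our subexpressions are functions of an argument rather than values.

\begin{proposition}\label{prop:evaluate}
Let $\Phi$ be given by an admissible expression of depth $O(\log n)$. Suppose that the label of a node can be found in space $O(\log n)$ from the path that leads to it from the root. Then $\Phi$ can be evaluated at any point in space $O(\log n\log\log n)$.
\end{proposition}

\begin{proof}
We use three registers. For each subexpression $\Psi$ and each way of naming the registers $X,Y,Z$, we give a routine that performs $Y\leftarrow Y+\Psi(X)$ and leaves $X$ and $Z$ as it found them, whatever their contents.

At a leaf we do this directly, using $O(\log n)$ bits of scratch space. For a sum we call the routines for the two summands. For a composition $\Psi_1\circ\Psi_2$ we carry out the following five steps for each $\lambda\in\F^\times$:
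\begin{gather*}
Z\leftarrow\lambda Z,\qquad Z\leftarrow Z+\Psi_2(X),\qquad Y\leftarrow Y+\Psi_1(Z),\\
Z\leftarrow Z+\Psi_2(X),\qquad Z\leftarrow\lambda^{-1}Z.
\end{gather*}
Since the characteristic is two, this restores $Z$. In total it adds to $Y$ the sum over $\lambda$ of $\Psi_1(\lambda Z+\Psi_2(X))$. This is a polynomial in $\lambda$ of degree at most $|\F|-2$, with constant term $\Psi_1(\Psi_2(X))$. We have $\sum_\lambda\lambda^k=0$ for $1\le k\le|\F|-2$, and $\sum_\lambda1=1$. Hence the amount added is exactly $\Psi_1(\Psi_2(X))$.

Each pending call needs to remember only $\lambda$, the current step, and the naming of the registers. This is $O(\log\log n)$ bits, and the pending calls together record the path from the root. The registers and the scratch space are shared by all calls.
\end{proof}

To check admissibility we will use the following bound, in which the degrees of the maps $\Phi_k$ are not multiplied by anything.

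\begin{lemma}[Branching]\label{lem:branch}
Let $c_0\in\E^r$ be a constant, let $c(z)$ and $\Phi_k(z)$ be polynomial maps, and let
\[
\Phi(z)=E(c(z))+\sum_kB_k\bigl(c(z),\ \Phi_k(A_k(c_0,z))\bigr),
\]
where $E$, $A_k$, and $B_k$ are explicit, and $A_k$ and $B_k$ are affine in their second arguments. Then $\deg\Phi\le\Delta\deg c+\max_k\deg\Phi_k$.
\end{lemma}

\begin{proof}
The map $z\mapsto A_k(c_0,z)$ is affine, so composing $\Phi_k$ with it does not raise the degree. The map $B_k$ combines the coordinates of the result affinely, with coefficients of degree at most $\Delta\deg c$ in $z$.
\end{proof}

We think of $c(z)$ as control data that selects one branch $k$. The other maps $\Phi_k$ are also evaluated, possibly at meaningless arguments, but the corresponding $B_k$ return zero.

\section{Computing addresses in small space}\label{sec:compute}

In this section we prove that the address of the input word can be computed by an admissible expression of depth $O(\log n)$. Padding $w$ with identity letters, we assume that $n=2^H$.

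\subsection{Records and fingerprints}

A \newword{name of level $h$} is a triple $a=(k,k',\pi)$, where $\pi\in\Sym(M)$ and $\{k,k'\}=\{l2^h,(l+1)2^h\}$ for some $0\le l<2^{H-h}$. If $h>0$, its \newword{children} are the $4\cdot M!$ names of level $h-1$ that belong to the two halves of this interval. Let $S_a$ be the address $\alpha(g_k,g_{k'},\pi)$, with each letter written as a block of bits of a fixed length. From now on positions are counted in bits, and $\ell_a=O(n)$ denotes the length of $S_a$.

Suppose that $\theta$ is safe. If $a$ has positive level, then Proposition~\ref{prop:splice}, applied with $y=g_{(k+k')/2}$, gives children $a'$ and $a''$ and a decomposition
\begin{equation}\label{eq:pieces}
S_a=S_{a'}[0,p_a)\cdot J_a\cdot S_{a''}[p'_a,\ell_{a''}).
\end{equation}
We call these the three \newword{pieces} of $S_a$. Put $q_a=p_a+|J_a|$ and $\mu_a=p'_a-q_a$, so that a position $x\ge q_a$ of $S_a$ corresponds to the position $x+\mu_a$ of $S_{a''}$. If $a$ has level zero, put $J_a=S_a$. Let $L=O(\log n)$ be an upper bound for all of the lengths $|J_a|$.

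We compare strings using fingerprints, in the manner of Karp and Rabin \cite{KR}. Let $\K$ be an extension of $\E$ with $2^N$ elements, where $N=O(\log n)$. We require that $N\ge16\log n$, and that $N$ exceed the number of bits in $2L+2\Lambda+2$ letters. Elements of $\K$ are written in coordinates over $\E$, so multiplication by a fixed element of $\K$ is $\E$-linear. For a generator $\gamma$ of $\K^\times$, the \newword{fingerprints} of $S_a$ are
\[
\varphi_a(i)=\sum_{x<i}S_a[x]\,\gamma^x\qquad(0\le i\le\ell_a).
\]
We call $\gamma$ \newword{faithful} if, for all names $a,b$ and all $i\le u$ and $e$ for which the subwords below exist,
\begin{equation}\label{eq:faithful}
S_a[i,u)=S_b[i-e,u-e)\iff\varphi_a(u)-\varphi_a(i)=\gamma^e\bigl(\varphi_b(u-e)-\varphi_b(i-e)\bigr).
\end{equation}

\begin{lemma}\label{lem:faithful}
For each $\theta$, the proportion of generators of $\K^\times$ that are not faithful is $O(1/n)$.
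\end{lemma}

\begin{proof}
There are $O(n)$ names, and so $O(n^5)$ choices of $a,b,i,u,e$. For each choice, \eqref{eq:faithful} can fail only if $\gamma$ is a root of a certain nonzero polynomial of degree $O(n)$. This excludes $O(n^6)$ elements. A cyclic group of order $m$ has at least $\sqrt{m/2}$ generators, so $\K^\times$ has at least $n^8/2$.
\end{proof}

Two further observations will be used. First, $1,\gamma,\dots,\gamma^{N-1}$ are linearly independent over the prime field. So if $u-i\le N$, the subword $S_a[i,u)$ can be recovered from $i$, $u$, $\varphi_a(i)$, and $\varphi_a(u)$ by exhaustive search in space $O(\log n)$. Second, an integer $i$ with $|i|=O(n)$ can be recovered from $\gamma^i$ in the same way. We will pass positions to polynomial maps in the form $\gamma^i$, since shifting a position is then a linear operation.

\begin{definition}[Record]
The \newword{record} of a name $a$ consists of $\ell_a$, $J_a$, and the final permutation of the address, together with the following if $a$ has positive level:
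\[
a',\quad a'',\quad p_a,\quad p'_a,\quad\varphi_{a'}(p_a),\quad\varphi_{a''}(p'_a).
\]
\end{definition}

A record occupies $O(\log n)$ bits. Every tuple formed below consists of a bounded number of items of this size, and we choose $r$ so that all such tuples fit in $\E^r$.

\subsection{The recursion}

For names $a$ and $b$ of the same level, we will construct three polynomial maps. When $\theta$ is safe and $\gamma$ is faithful, they are to behave as follows.
\begin{description}
\item[(Record)] The map $\Rec_a$ is constant, and its value is the record of $a$.
\smallskip
\item[(Prefix)] We have $P_a(\gamma^i)=\varphi_a(i)$ for $0\le i\le\ell_a$.
\smallskip
\item[(Search)] Suppose that $i\ge0$ and $i-e\ge0$, and that there is a position $x\ge i$ for which $S_a[x]$ and $S_b[x-e]$ both exist and differ. If $x^*$ is the least such position, then $Q_{a,b}(\gamma^i,\gamma^e)=\gamma^u$ for some integer $u$ with $x^*-L<u\le x^*$.
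\end{description}

\begin{proposition}\label{prop:recursion}
For each $\theta\in\Theta$ and each generator $\gamma$ of $\K^\times$, there are maps $\Rec_a$, $P_a$, and $Q_{a,b}$ given by expressions that satisfy the hypotheses of Proposition~\ref{prop:evaluate}. If $\theta$ is safe and $\gamma$ is faithful, they satisfy \textup{(Record)}, \textup{(Prefix)}, and \textup{(Search)}.
\end{proposition}

\begin{proof}
We use induction on the level $h$, and describe the maps under the assumption that $\theta$ is safe and $\gamma$ is faithful. The same expressions are used for all other parameters. To make each explicit map total, we run its program with a fixed space bound and a step counter. For the maps $A_k$ and $B_k$ of Lemma~\ref{lem:branch}, the program computes the coefficients of an affine map from the first argument, and these are taken to be zero if it fails. Thus the degree bounds below hold for all $\theta$ and $\gamma$.

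At level zero, $\Rec_a$ is an explicit constant by the remark after Lemma~\ref{lem:contract}, and $P_a$ is explicit. Since $\ell_a\le L$, we can take $Q_{a,b}(\gamma^i,\gamma^e)=\gamma^i$. Now suppose that $h>0$.

\smallskip
\emph{The map $\Rec_a$.} Write $a=(k,k',\pi_0)$ and $k''=(k+k')/2$, and consider the children $b=(k'',k,1)$ and $b'=(k'',k',1)$. We proceed in five stages.
\begin{enumerate}
\item Evaluate $\Rec$ for all children of $a$.
\item Let $\ell=\min\{\ell_b,\ell_{b'}\}$, and evaluate $P_b(\gamma^\ell)$, $P_{b'}(\gamma^\ell)$, and $Q_{b,b'}(\gamma^0,\gamma^0)$. If the first two values agree, then $\ell$ is the length of the longest common prefix of $S_b$ and $S_{b'}$. Otherwise the third value gives this length to within $L$.
\item Take the window that begins one letter before the letter containing the position just found, and extends for $L+2\Lambda+2$ letters, truncating it at the ends of the strings. Evaluate $P_b$ and $P_{b'}$ at the ends of this window, and recover the corresponding subwords of $S_b$ and $S_{b'}$.
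\item These subwords determine the number $c$ of Proposition~\ref{prop:splice}. The permutation $\pi$ appears in the record of $a'=(k,k'',\pi_0)$, and relabeling the subwords by $\pi$ gives the letters that the proposition requires. So an explicit map produces $J_a$, $a''$, $p_a$, $p'_a$, $\ell_a$, and the final permutation.
\item Evaluate $P$ for every child at $\gamma^{p_a}$ and at $\gamma^{p'_a}$, and keep the two values that belong in the record.
\end{enumerate}
Each stage applies explicit maps and boundedly many maps of level $h-1$ to the results of earlier stages. None of this depends on the argument, so $\Rec_a$ is a constant in $\E^r$.

\smallskip
\emph{The map $P_a$.} By \eqref{eq:pieces}, we have
\[
\varphi_a(i)=
\begin{cases}
\varphi_{a'}(i)&\text{if }i\le p_a,\\[3pt]
\varphi_{a'}(p_a)+\sum_{p_a\le x<i}J_a[x-p_a]\,\gamma^x&\text{if }p_a<i\le q_a,\\[3pt]
\varphi_a(q_a)+\gamma^{-\mu_a}\bigl(\varphi_{a''}(i+\mu_a)-\varphi_{a''}(p'_a)\bigr)&\text{if }i>q_a.
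\end{cases}
\]
Here $\varphi_a(q_a)$ is given by one of the first two cases, and is an explicit function of the record. This formula has the shape described in Lemma~\ref{lem:branch}, with $c_0=\Rec_a$ and $c(z)=(z,\Rec_a)$. There are two branches for each child, which apply the child's map $P$ to $z$ and to $\gamma^{\mu_a}z$, respectively. Since $\deg c=1$, induction gives
\[
\deg P_a\le(h+1)\Delta.
\]

\smallskip
\emph{The map $Q_{a,b}$.} Let $i$, $e$, and $x^*$ be as in (Search), and consider the five candidates
\[
i,\qquad p_a,\qquad q_a,\qquad p_b+e,\qquad q_b+e.
\]
Let $u$ be the largest candidate in $[i,x^*]$. A candidate $v$ lies in this interval exactly when $v\ge i$ and the subwords $S_a[i,v)$ and $S_b[i-e,v-e)$ exist and are equal. By \eqref{eq:faithful}, we can therefore find $u$ from the two records and the values of $\varphi_a(v)$ and $\varphi_b(v-e)$ at the five candidates. Let the control data $c(z)$ consist of $z=(\gamma^i,\gamma^e)$, the two records, and these ten values. Each of the ten is obtained by applying $P_a$ or $P_b$ to an explicit function of $z$ and the records, so $\deg c\le(H+1)\Delta^2$.

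No candidate lies in $(u,x^*]$. Hence $u$ and $x^*$ lie in the same piece of $S_a$, and $u-e$ and $x^*-e$ lie in the same piece of $S_b$. If one of these pieces is $J_a$ or $J_b$, then $x^*-u<L$, and we return $\gamma^u$. Otherwise the pieces are copied from children $\tilde a$ and $\tilde b$, with shifts $\mu\in\{0,\mu_a\}$ and $\nu\in\{0,\mu_b\}$. The first mismatch between $S_{\tilde a}[x]$ and $S_{\tilde b}[x-(e+\mu-\nu)]$ with $x\ge u+\mu$ then occurs at $x=x^*+\mu$, so we return
\[
\gamma^{-\mu}\,Q_{\tilde a,\tilde b}\bigl(\gamma^{u+\mu},\ \gamma^{e+\mu-\nu}\bigr).
\]
We make one branch for each choice of the candidate, the two pieces, and the two children. Fix a branch, and fix the records $c_0=(\Rec_a,\Rec_b)$. Then $\gamma^{u+\mu}$ is a constant multiple of $\gamma^i$, of $1$, or of $\gamma^e$, and $\gamma^{e+\mu-\nu}$ is a constant multiple of $\gamma^e$. So the new argument is affine in $z$, and Lemma~\ref{lem:branch} applies. By induction,
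\[
\deg Q_{a,b}\le(h+1)(H+1)\Delta^3.
\]

\smallskip
It remains to check the hypotheses of Proposition~\ref{prop:evaluate}. In every composition above, the outer map is explicit or is one of the maps $P$ and $Q$. Its degree is therefore at most $(H+1)^2\Delta^3=O(\log^8n)$. Since $|\F|\ge\log^9n$, the expressions are admissible for large $n$.

The expression for $\Rec_a$ is a template of bounded size filled in with expressions of level $h-1$. The expression for $P_a$ is a bounded template that also uses $\Rec_a$, and the one for $Q_{a,b}$ is a bounded template that also uses $\Rec_a$, $\Rec_b$, $P_a$, and $P_b$. Thus the depth grows by a bounded amount at each level, and is $O(\log n)$ in all. Finally, we can find the label of a node by following the path to it through these templates, remembering only our place in the current template and the names involved. This takes space $O(\log n)$.
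\end{proof}

\section{Algorithms for hyperbolic groups}\label{sec:end}

We now prove the three theorems from the introduction. If $G$ is elementary, we replace it by $G*F_2$, with the generating set enlarged by a basis of $F_2$. The retraction onto $G$ shows that this changes neither equality, nor conjugacy, nor geodesic words for elements of $G$. We may therefore continue to assume that $G$ is non-elementary. Inputs of bounded length are handled by a table.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $a=(0,n,1)$, so that $S_a$ encodes the address $\alpha(1,g_n,1)$. Suppose first that $\theta$ is safe and $\gamma$ is faithful. By Propositions~\ref{prop:evaluate} and~\ref{prop:recursion}, we can compute $\ell_a$ and any bit
\[
S_a[i]=\gamma^{-i}\bigl(\varphi_a(i+1)-\varphi_a(i)\bigr)
\]
in space $O(\log n\log\log n)$. We have $g_n=1$ if and only if the address has two letters and its lift begins and ends at the same set, so this decides whether $w$ represents the identity.

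For other parameters the answer may be wrong, but the procedure still halts within the same space. We run it for every $\theta\in\Theta$ and every generator $\gamma$ of $\K^\times$, reusing the space, and return the majority answer. The parameters and counters occupy $O(\log n)$ bits, and the majority is correct by Lemmas~\ref{lem:safe} and~\ref{lem:faithful}.
\end{proof}

For the conjugacy problem we need a version of a standard fact about conjugators, whose short proof we include.

\begin{lemma}\label{lem:conj}
There is a finite set $F\subseteq G$ with the following property. If $u$ and $v$ are geodesic words for conjugate elements $g$ and $h$, then $x^{-1}gx=h$ for some $x=u'f(v')^{-1}$, where $u'$ is a prefix of $u$, $v'$ is a prefix of $v$, and $f\in F$.
\end{lemma}

\begin{proof}
In this proof all distances are in the word metric. Let $U$ be the set of points $g^ku'$, where $k\in\mathbb{Z}$ and $u'$ is a prefix of $u$. For each $x$ with $x^{-1}gx=h$, let $V_x$ be the set of points $xh^kv'$, defined similarly. These sets are invariant under $g$. Choose $x$ and a geodesic $p_0,\dots,p_m$ from $U$ to $V_x$ with $m$ as small as possible. Then $p_l$ has distance $l$ from $U$ and distance $m-l$ from $V_x$.

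This geodesic, its translate by $g$, and the paths from $p_0$ to $gp_0$ in $U$ and from $p_m$ to $gp_m$ in $V_x$ form a geodesic hexagon. There is a constant $\delta'$ such that every vertex on a side of such a hexagon is within $\delta'$ of a vertex on another side. So if $\delta'<l<m-\delta'$, then $p_l$ is within $\delta'$ of some $gp_{l'}$. Comparing distances to $U$ gives $|l-l'|\le\delta'$, and hence $p_l^{-1}gp_l$ has length at most $2\delta'$.

If two such indices $l_1<l_2$ gave the same element, then $z=p_{l_1}p_{l_2}^{-1}$ would commute with $g$, and $zp_m\in V_{zx}$ would be at distance less than $m$ from $p_0$. Thus $m$ is bounded. Writing $p_0=g^ku'$ and $p_m=xh^{k'}v'$, we find that $u'(p_0^{-1}p_m)(v')^{-1}=g^{k'-k}x$, which conjugates $g$ to $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Each marked set $(\sigma,f)$ has a distinguished point, namely the first coordinate of $f(1)$. An edge of $\Gamma$ determines the group element leading from the distinguished point of its origin to that of its terminus. Substitute a fixed geodesic word for this element for each letter of $\alpha(1,g_n,1)$. We obtain a word $u$ for $g_n$, which by Lemma~\ref{lem:shape} is a quasi-geodesic with uniform constants. It therefore asynchronously fellow travels the shortlex word for $g_n$, at a uniformly bounded distance $K$.

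The shortlex words of a hyperbolic group form a regular language \cite{ECHLPT}. Hence the pairs $(u,v)$ such that $v$ is shortlex, $u$ and $v$ represent the same element, and $u$ and $v$ asynchronously $K$-fellow travel form a rational relation. This relation is the graph of a partial function. By the theorem of Elgot and Mezei \cite{EM}, such a function is computed by two deterministic finite transducers in succession, one reading in each direction, and so it is computable in logarithmic space.

We compose this function with the procedure in the proof of Theorem~\ref{thm:A}, recomputing each letter of $u$ when it is needed. For a safe $\theta$ and a faithful $\gamma$ the result is the shortlex word for $g_n$. For other parameters, we cut off the computation if it exceeds its bounds. Taking the majority over all parameters at each position of the output proves the first statement.

Given the normal forms of $g$ and $h$, Lemma~\ref{lem:conj} reduces their conjugacy to $O(n^2)$ instances of the word problem, each of length $O(n)$. We test these in turn using Theorem~\ref{thm:A}. Only a bounded number of procedures are composed, so the total space is $O(\log n\log\log n)$.
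\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By a theorem of Sudborough \cite{Sud}, LOGDCFL consists of the languages accepted in polynomial time by deterministic machines that have a work tape of logarithmic size together with one stack. Fix a safe threshold $\theta$. For $k=1,\dots,n$ in turn, we keep the address $\alpha(1,g_k,1)$ on the stack with its last letter on top, and we keep its length on the work tape.

To pass from $k$ to $k+1$, apply Proposition~\ref{prop:splice} with $(x,y,z)=(1,g_k,g_{k+1})$ and $\pi_0=1$. The top letter determines $\pi$, and $u$ is the reverse of the word on the stack. The word $v$ has bounded length and can be computed directly, so $c$ is bounded. Thus the letters of $u$ that are needed, and those that are to be replaced, all come from the top $O(\log n)$ letters of the stack. We pop these onto the work tape, compute the new end of the address, and push it. After the last step we check whether the address has two letters and its lift begins and ends at the same set.

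We do this for each of the $n^5$ thresholds in $\Theta$, abandoning any run in which a subroutine exceeds its bounds, and we empty the stack between runs. The total time is polynomial, and the majority answer is correct by Lemma~\ref{lem:safe}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ancona} A.~Ancona, \emph{Positive harmonic functions and hyperbolicity}, in Potential theory: surveys and problems (Prague, 1987), Lecture Notes in Math. 1344, Springer, 1988, 1--23.

\bibitem{BFLW} L.~Bartholdi, M.~Figelius, M.~Lohrey, and A.~Wei\ss, \emph{Groups with ALOGTIME-hard word problems and PSPACE-complete compressed word problems}, ACM Trans. Comput. Theory \textbf{14} (2022).

\bibitem{BBM} J.~Belk, C.~Bleak, and F.~Matucci, \emph{Rational embeddings of hyperbolic groups}, J. Comb. Algebra \textbf{5} (2021), 123--183.

\bibitem{BBMZ} J.~Belk, C.~Bleak, F.~Matucci, and M.~C.~B.~Zaremsky, \emph{Hyperbolic groups satisfy the Boone--Higman conjecture}, arXiv:2309.06224.

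\bibitem{BC} M.~Ben-Or and R.~Cleve, \emph{Computing algebraic formulas using a constant number of registers}, SIAM J. Comput. \textbf{21} (1992), 54--58.

\bibitem{BHM} S.~Blach\`ere, P.~Ha\"issinsky, and P.~Mathieu, \emph{Harmonic measures versus quasiconformal measures for hyperbolic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{44} (2011), 683--721.

\bibitem{Cai} J.-Y.~Cai, \emph{Parallel computation over hyperbolic groups}, Proc. 24th ACM Symposium on Theory of Computing, 1992, 106--115.

\bibitem{CST} R.~Canary, M.~Stover, and K.~Tsouvkas, \emph{New nonlinear hyperbolic groups}, Bull. Lond. Math. Soc. \textbf{51} (2019), 547--553.

\bibitem{CM} J.~Cook and I.~Mertz, \emph{Tree evaluation is in space $O(\log n\cdot\log\log n)$}, Proc. 56th ACM Symposium on Theory of Computing, 2024, 1268--1278.

\bibitem{Cook} S.~A.~Cook, \emph{Deterministic CFL's are accepted simultaneously in polynomial time and log squared space}, Proc. 11th ACM Symposium on Theory of Computing, 1979, 338--345.

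\bibitem{DG} F.~Dahmani and V.~Guirardel, \emph{Foliations for solving equations in groups: free, virtually free, and hyperbolic groups}, J. Topol. \textbf{3} (2010), 343--404.

\bibitem{EEO} M.~Elder, G.~Elston, and G.~Ostheimer, \emph{On groups that have normal forms computable in logspace}, J. Algebra \textbf{381} (2013), 260--281.

\bibitem{EM} C.~C.~Elgot and J.~E.~Mezei, \emph{On relations defined by generalized finite automata}, IBM J. Res. Develop. \textbf{9} (1965), 47--68.

\bibitem{ECHLPT} D.~B.~A.~Epstein, J.~W.~Cannon, D.~F.~Holt, S.~V.~F.~Levy, M.~S.~Paterson, and W.~P.~Thurston, \emph{Word processing in groups}, Jones and Bartlett, 1992.

\bibitem{Goldreich} O.~Goldreich, \emph{On the Cook--Mertz tree evaluation procedure}, Electronic Colloquium on Computational Complexity, 2024.

\bibitem{Holt} D.~F.~Holt, \emph{Word-hyperbolic groups have real-time word problem}, Internat. J. Algebra Comput. \textbf{10} (2000), 221--227.

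\bibitem{Kapovich} M.~Kapovich, \emph{Representations of polygons of finite groups}, Geom. Topol. \textbf{9} (2005), 1915--1951.

\bibitem{KR} R.~M.~Karp and M.~O.~Rabin, \emph{Efficient randomized pattern-matching algorithms}, IBM J. Res. Develop. \textbf{31} (1987), 249--260.

\bibitem{LZ} R.~J.~Lipton and Y.~Zalcstein, \emph{Word problems solvable in logspace}, J. ACM \textbf{24} (1977), 522--526.

\bibitem{Lohrey} M.~Lohrey, \emph{Decidability and complexity in automatic monoids}, Internat. J. Found. Comput. Sci. \textbf{16} (2005), 707--722.

\bibitem{NS} B.~Nica and J.~\v{S}pakula, \emph{Strong hyperbolicity}, Groups Geom. Dyn. \textbf{10} (2016), 951--964.

\bibitem{OAI} OpenAI, \emph{A torsion-free hyperbolic group that is not residually finite}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{RS} E.~Rips and Z.~Sela, \emph{Canonical representatives and equations in hyperbolic groups}, Invent. Math. \textbf{120} (1995), 489--512.

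\bibitem{Simon} H.-U.~Simon, \emph{Word problems for groups and contextfree recognition}, in Fundamentals of Computation Theory, Akademie-Verlag, 1979, 417--422.

\bibitem{Sud} I.~H.~Sudborough, \emph{On the tape complexity of deterministic context-free languages}, J. ACM \textbf{25} (1978), 405--414.

\end{thebibliography}

\end{document}
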